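# Local uniformization in characteristic $p>d!$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove local uniformization for every valuation on a variety of dimension $d$ over an infinite perfect field of characteristic $p>d!$. The function field is not extended, and the bound on $p$ depends only on $d$. Imperfect ground fields are allowed if the residue field of the valuation is separable over the ground field. The proof combines a translation argument, resembling the "wiggling" argument from Anscombe's work on separably tame fields, with a valuative form of Albanese's multiplicity bound. We give applications to large fields and to equations over $\mathbb F_q((t))$.

## 1. Introduction

Local uniformization is the local form of resolution of singularities. Given a valuation on a function field, it asks for a model that is regular at the center of the valuation.

### Previous results

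Zariski [Za] proved local uniformization in characteristic zero. In characteristic $p$, Abhyankar proved it for surfaces [Ab1], and for threefolds over algebraically closed fields with $p>3!$ [Ab3]. Cossart and Piltant [CP] settled dimension three for all $p$.

In dimension at least four it is known for special valuations, notably Abhyankar valuations [KK1, Cu2]. For arbitrary valuations it is known after a finite extension of the function field [dJ, KK2], which may be taken purely inseparable [Tem]. Cutkosky and Mourtada [CM] reduce the multiplicity of a hypersurface, assuming a defectless projection and embedded local uniformization on its base. Spreading out Hironaka's theorem gives resolution for large $p$, but with a bound that depends on the defining equations.

To my knowledge, local uniformization had not been established for any pair $(d,p)$ with $d\ge4$ and $p>0$. Knaf and Kuhlmann [KK3] record it as open in 2026. There are preprints announcing resolution in all characteristics (see [Hu, Ti]). I have not verified them and do not use them.

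### Results

**Theorem A.** *Let $k$ be an infinite field of characteristic $p>d!$, and let $F/k$ be finitely generated of transcendence degree at most $d$. Let $v$ be a valuation of $F$, trivial on $k$, whose residue field is separable over $k$. Then every finite subset of the valuation ring $\mathcal O_F$ lies in a smooth $k$-subalgebra $A\subset\mathcal O_F$ with fraction field $F$.*

Separability is automatic when $k$ is perfect. For example, every valuation on a fourfold over an algebraically closed field of characteristic $p\ge29$ can be uniformized.

Write $vF$, $Fv$ and $F^h$ for the value group, residue field and henselization. The *transcendence defect* is
$$\delta(F,v)=\operatorname{trdeg}(F/k)-\dim_{\mathbb Q}(vF\otimes\mathbb Q)-\operatorname{trdeg}(Fv/k)\ \ge 0 .$$
Call $(F,v)$ **ruled** if $F^h=E(x)^h$, where $E\subset F^h$ is a finitely generated extension of $k$, the element $x$ is transcendental over $E$, the group $vF/vE$ is torsion, and $Fv/Ev$ is algebraic.

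Theorem A follows from the next two theorems. In both, $k$ is infinite, $F/k$ is finitely generated of transcendence degree at most $d$, and $Fv/k$ is separable.

**Theorem B.** *Let $k$ have any characteristic. If every such $(F,v)$ of rank one with $\delta(F,v)>0$ is ruled, then the conclusion of Theorem A holds for $k$ and $d$.*

**Theorem C.** *If $\operatorname{char}k=p>d!$, then every such $(F,v)$ of rank one with $\delta(F,v)>0$ is ruled.*

I do not treat $p\le d!$ or global resolution. For finite $k$, applying Theorem A over $\bar k$ gives uniformization only after a finite extension of constants.

### Sources of the method and related work

One step in the proof of Theorem B resembles the *wiggling* argument of Anscombe [An, §4.1], who notes its use by van der Schaaf and Soto Moreno. There, a generator of an immediate extension can be moved within a ball without changing its quantifier-free type, and it is moved into general position. Here we move $x$ within a ball on which finitely many given functions keep their leading terms. The generic translate of $v$ has smaller transcendence defect. A regular model for it also serves almost every actual translate, and can then be translated back to $v$.

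Theorem C applies Albanese's degree count, the source of the bound in [Ab3] (see also [Cu1]), to a degeneration determined by $v$. The use of such degenerations is in the spirit of Teissier [Tei]. Induction on the transcendence defect appears in [Tem], and descent from the henselization in dimension three appears in [CP].

## 2. Conventions and standard tools

Throughout, $k$ is an infinite field. A *valued function field* is a finitely generated extension $F/k$ with a valuation $v$, trivial on $k$, **such that $Fv/k$ is separable**. We fix an extension of $v$ to $\bar F$ and take henselizations inside $\bar F$. In rank one we regard $vF$ as a subgroup of $\mathbb R$.

For a subring $A\subset\mathcal O_F$, let $A_v$ be its localization at the center $A\cap\mathfrak m_F$. A *model* is a ring $A_v$, where $A\subset\mathcal O_F$ is a finitely generated $k$-algebra with fraction field $F$. A regular model has separable residue field over $k$, so it is a localization of a smooth $k$-subalgebra. It therefore suffices to put every finite subset of $\mathcal O_F$ in a regular model.

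We use the following known results.

**(T1)** (Perron; see [Za, KK1].) Given finitely many nonnegative elements of a finitely generated group $\Lambda\subset\mathbb R$, there is a basis of $\Lambda$ consisting of positive elements in which they all have nonnegative coordinates.

**(T2)** ([EP].) A finite immediate extension of a henselian field of residue characteristic $p$ has degree a power of $p$. A nontrivially valued separably closed field has divisible value group and algebraically closed residue field.

**(T3)** (Generalized stability theorem [Ku2].) If $\delta(F,v)=0$, then $vF$ and $Fv/k$ are finitely generated, and $F^h$ has no proper finite immediate extension.

**(T4)** ([Ab2, Lemma 12].) Let a two-dimensional regular local ring be dominated by a valuation ring of its fraction field, with algebraic residue extension. Then its iterated quadratic transforms along the valuation are regular, and their union is the valuation ring.

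We also use standard properties of Hilbert–Samuel multiplicity [Ma, §14]. Besides the associativity formula, these are:

- If the residue field of $R$ is infinite, some system of parameters has multiplicity $e(R)$.
- For a system of parameters, $e(a_1,\dots,a_n;R)\le e(a_2,\dots,a_n;R/a_1R)$.
- The multiplicity of a finite faithful module over a regular local ring equals its rank.

## 3. A form of uniformization that depends only on the henselization

In Sections 3–5, valuations have rank one.

Let $B\subset F$ be a finitely generated $k$-algebra with fraction field $F$, and let $0\ne\pi\in\mathfrak m_F$. A model $R$ is *$(B,\pi)$-admissible* if $\pi\in R$ and $R[1/\pi]$ is a localization of $B$. The statement that we carry through the induction is:

> **(U)** Every finite subset of $\mathcal O_F$ lies in a regular $(B,\pi)$-admissible model.

**Lemma 3.1.**

(a) *Property (U) does not depend on $(B,\pi)$.*

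(b) *Let $R$ be a regular $(B,\pi)$-admissible model and $Z\subset R$ a finite set. Then $R=A_v$ for a regular finitely generated $k$-algebra $A\supset Z\cup\{\pi\}$ such that $A[1/\pi]=B[1/h]$ for some $h\in B$.*

*Proof.* (a) Let $(B',\pi')$ be another pair. Choose nonzero $h\in B$ and $h'\in B'$ with $B[1/h]=B'[1/h']$. For large $l$, the elements $\pi'$, $\pi^l/h$, $\pi^l/\pi'$ and $\pi'^l/\pi$ lie in $\mathcal O_F$. If a $(B,\pi)$-admissible model $R$ contains them, then $R[1/\pi']=R[1/\pi]$ is a localization of $B[1/h]$, and hence of $B'$.

(b) Write $R=A_v$ with $A\supset Z\cup\{\pi\}$ finitely generated. There is $h\in B$, invertible in $R[1/\pi]$, with $A\subset B[1/h]$. There is then $a\in A$ with $v(a)=0$ such that $B[1/h]\subset A[1/(a\pi)]$. Since the regular locus is open, we may also assume that $A[1/a]$ is regular. Now $A[1/(a\pi)]=B[1/h][1/(a\pi)]$ is a principal localization of $B$. Replace $A$ by $A[1/a]$. ∎

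**Proposition 3.2.** *If two valued function fields have the same henselization, then (U) holds for one if and only if it holds for the other.*

*Proof.* Comparing both with their compositum, we reduce to a finite extension $F\subset F'\subset F^h$, of degree $n$ say.

Since $F^h$ is the decomposition field, the inclusion is the only $F$-embedding $\sigma:F'\to\bar F$ with $v\circ\sigma=v$. By approximation, choose $\theta\in F'$ with $v(\theta-1)>0$ and with $v(\sigma\theta)>0$ for all other $\sigma$. Then
$$P(T)=\prod_\sigma(T-\sigma\theta)\in\mathcal O_F[T]$$
reduces to $T^{n-1}(T-1)$. So $\theta$ is a simple root, $F'=F(\theta)$, and $v(P'(\theta))=0$. The ring $\mathcal O_F[\theta]_v$ is a localization of an étale $\mathcal O_F$-algebra, so it is normal. It therefore contains the integral closure of $\mathcal O_F$ in $F'$, and equals $\mathcal O_{F'}$.

*Ascent.* Assume (U) for $F$, and let $Z\subset\mathcal O_{F'}$ be finite. Take a regular $(B,\pi)$-admissible model $R$ that contains the coefficients of $P$ and is large enough that $Z\subset R[\theta]_v$. The ring $R[\theta]_v$ is a localization of an étale $R$-algebra, so it is regular. It is $(B[\theta],\pi)$-admissible.

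*Descent.* Assume (U) for $F'$. Fix $0\ne\pi\in\mathfrak m_F$ and a finitely generated algebra $A\subset\mathcal O_F$, with fraction field $F$ and containing $\pi$, such that $P-T^{n-1}(T-1)\in\pi A[T]$. Put
$$A'=A[\theta,\ 1/\theta,\ 1/P'(\theta)].$$
Then $A'$ is étale over $A$ and $A'/\pi A'=A/\pi A$. Hence $A'/\pi^lA'=A/\pi^lA$ for all $l$.

Let $Z\subset\mathcal O_F$ be finite. Choose a regular $(A',\pi)$-admissible model $R'$ of $F'$ containing $A'\cup Z$. By Lemma 3.1(b), $R'=A''_v$ for a ring
$$A''=A'[a_1/h,\dots,a_s/h],\qquad h,a_i\in A',$$
in which $h$ divides some $\pi^l$. Thus $R'$ is the local ring, at the center of $v$, of the blow-up of the ideal $I'=(h,a_1,\dots,a_s,\pi^l)$ of $A'$.

Since $\pi^l\in I'$, we have $I'=IA'$ for an ideal $I\subset A$ containing $\pi^l$. Let $h_0\in I$ have least value, and put $R=A[I/h_0]_v$. Blowing up commutes with flat base change, so the local homomorphism $R\to R'$ is faithfully flat. Therefore $R$ is regular, and $Z\subset R'\cap F=R$. Finally $A[I/h_0][1/\pi]=A[1/(h_0\pi)]$, so $R$ is $(A,\pi)$-admissible. ∎

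The next lemma is essentially the theorem of Knaf and Kuhlmann [KK1]. We include the argument in order to obtain admissibility.

**Lemma 3.3.** *If $\delta(F,v)=0$, then (U) holds.*

*Proof.* The extension $Fv/k$ is finitely generated and separable. By Hensel's lemma, $Fv$ lifts to a subfield $\kappa\subset F^h$ containing $k$. Choose $u_1,\dots,u_r\in\mathfrak m_F$ whose values form a basis of $vF$. By (T3), $F^h=\kappa(u)^h$. By Proposition 3.2 we may assume $F=\kappa(u)$.

Every element of $\mathcal O_F$ is a quotient $f/g$ with $v(g)=0$, where $f$ and $g$ are $\kappa$-linear combinations of Laurent monomials in $u$ of nonnegative value. Given a finite set $Z\subset\mathcal O_F$, (T1) therefore gives a new monomial basis $u'_1,\dots,u'_r\in\mathfrak m_F$ such that all $u_i$ lie in $\kappa[u']$ and $Z\subset\kappa[u']_{(u')}$.

This local ring is a regular model. It is $(C[u^{\pm1}],u_1\cdots u_r)$-admissible, where $C$ is any fixed finitely generated $k$-algebra with fraction field $\kappa$. ∎

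## 4. Wiggling

In this section $F=E(x)$, where $x$ is transcendental over $E\supset k$, the group $vF/vE$ is torsion, and $Fv/Ev$ is algebraic. The group $vE$ is nonzero, so it is either dense in $\mathbb R$ or discrete.

**Proposition 4.1.** *Suppose that $vE$ is dense. Suppose that (U) holds for every rank one valuation $w$ of $F/k$ with separable residue field and $\delta(F,w)<\delta(F,v)$. Then (U) holds for $v$.*

*Proof.* Fix a finitely generated $k$-algebra $B_E$ with fraction field $E$, and fix $0\ne\pi\in\mathfrak m_E$. We prove (U) for the pair $(B_E[x],\pi)$.

Let $Z\subset\mathcal O_F\setminus\{0\}$ be finite. Let $\mathcal F$ be a finite set of nonzero polynomials over $E$ containing a numerator and a denominator for each element of $Z$.

*Step 1: the ball.* The extension $\bar E(x)/\bar E$ is immediate, so the set $\{v(x-\beta):\beta\in\bar E\}$ has no maximum. As $vE$ is dense, we can choose $\beta\in\bar E$ and $c\in E^\times$ such that
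$$v(x-\rho)<v(c)<v(x-\beta)\quad\text{for every root $\rho$ of every $f\in\mathcal F$.}\tag{1}$$
For any nonzero polynomial $f$ over $E$, define $f_i\in F$ by
$$\frac{f(x+cT)}{f(x)}=\prod_{\rho}\Bigl(1+\frac{cT}{x-\rho}\Bigr)=1+\sum_{i\ge1}f_iT^i.\tag{2}$$
The product runs over the roots of $f$, with multiplicity. For $f\in\mathcal F$, (1) gives $v(f_i)>0$.

*Step 2: the generic translate.* Let $v_G$ be the Gauss valuation on $F(T)$, given by $v_G(\sum a_iT^i)=\min v(a_i)$. Define a valuation $w$ on $F=E(x)$ by
$$w(f)=v_G\bigl(f(x+cT)\bigr).$$
It agrees with $v$ on $E$, and $vE\subset wF\subset vF$. Its residue field embeds in $Fv(T)$, so it is separable over $k$.

Let $q$ be the minimal polynomial of $\beta$ over $E$. By (1) and (2), $w(q(x))<v(q(x))$. Choose $n\ge1$ and $a\in E$ with $v(a)=n\,w(q(x))$. Then $q(x+cT)^n/a$ reduces to a nonzero polynomial in $Fv[T]$ with zero constant term. Hence $Fw/Ev$ is transcendental, and $\delta(F,w)<\delta(F,v)$. So (U) holds for $w$.

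For $f\in\mathcal F$ we have $w(f)=v(f)$, so $Z$ lies in the valuation ring $\mathcal O_w$. We also have $w(f_i)>0$. Indeed, viewing $f_i$ as a rational function of $x$, (2) gives
$$1+\sum_{i\ge1}f_i(x+cT)\,T'^i=\frac{1+\sum_i f_i(x)\,(T+T')^i}{1+\sum_i f_i(x)\,T^i}.$$
On the right, the coefficient of each positive power of $T'$ has positive $v_G$-value.

*Step 3: an actual translate.* Choose $b\in B_E$ with $c\in B_E[1/b]$, and put $B_1=B_E[1/b][x]$. By (U) for $w$ and Lemma 3.1, there is a regular finitely generated algebra $A\subset\mathcal O_w$ such that:

- $A$ contains $\pi$, $Z$, and all $f_i$ with $f\in\mathcal F$;
- $A[1/\pi]$ is a localization of $B_1$.

For $\alpha\in k$, let $g_\alpha$ be the $E$-automorphism $x\mapsto x+\alpha c$ of $F$. A nonzero polynomial over $Fv$ has finitely many zeros. So for each $a\in F$,
$$v(g_\alpha a)=w(a)\quad\text{for all but finitely many }\alpha\in k.$$
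Since $k$ is infinite, we can choose $\alpha$ such that this equality holds for a finite generating set of $A$ and for all $f_i$ with $f\in\mathcal F$.

Then $g_\alpha A\subset\mathcal O_F$, and $R=(g_\alpha A)_v$ is a regular model for $v$. Since $g_\alpha\pi=\pi$ and $g_\alpha B_1=B_1$, this model is $(B_E[x],\pi)$-admissible.

*Step 4: $R$ contains $Z$.* For $f\in\mathcal F$, put $T=-\alpha$ in (2) and apply $g_\alpha$. This gives
$$f=g_\alpha(f)\cdot\Bigl(1+\sum_{i\ge1}(-\alpha)^i\,g_\alpha(f_i)\Bigr).$$
Each $g_\alpha(f_i)$ lies in the maximal ideal of $R$, so the second factor is a unit of $R$. Hence each $z\in Z$ is a unit of $R$ times $g_\alpha(z)\in R$. ∎

**Proposition 4.2.** *Suppose that $vE$ is discrete and that (U) holds for $E$. Then (U) holds for $F$.*

*Proof.* Let $\pi$ be a uniformizer of $\mathcal O_E$, and fix $B_E$ as above. We may assume $x\in\mathcal O_F$. The residue of $x$ is algebraic over $Ev$, so $\mathcal O_E[x]_v$ is a two-dimensional regular local ring.

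Let $Z\subset\mathcal O_F$ be finite. By (T4), $Z$ lies in an iterated quadratic transform $S$ of this ring. Each quadratic transform introduces a denominator that divides $\pi$ in the new ring. So $S[1/\pi]$ is a localization of $E[x]$. As in Lemma 3.1(b), we can write
$$S=\mathcal O_E[y_1,\dots,y_n]_v,\qquad Z\cup\{x\}\subset\{y_1,\dots,y_n\},\qquad E[y]=E[x,1/h],$$
with $h\in E[x]$.

Let $P$ be the localization of the polynomial ring $\mathcal O_E[Y_1,\dots,Y_n]$ at the preimage of the maximal ideal of $S$. The kernel of $P\to S$ meets $\mathcal O_E$ in zero. Its height can thus be computed in $E[Y]$, and equals $n-1$. Both $P$ and $S$ are regular. So the kernel is generated by polynomials $G_1,\dots,G_{n-1}\in\mathcal O_E[Y]$ that are linearly independent in $\mathfrak m_P/\mathfrak m_P^2$.

Choose a regular $(B_E,\pi)$-admissible model $R_E$ of $E$ that contains the coefficients of the $G_i$. Take it large enough that $h\in R_E[1/\pi][x]$ and
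$$R_E[1/\pi][y]=R_E[1/\pi][x,1/h].$$
Then $R=R_E[y]_v$ is a $(B_E[x],\pi)$-admissible model containing $Z$.

It remains to show that $R$ is regular. Let $P_0$ be the localization of $R_E[Y]$ dominated by $P$. It is regular, and the $G_i$ are independent in $\mathfrak m_{P_0}/\mathfrak m_{P_0}^2$, since a relation there would give one in $\mathfrak m_P/\mathfrak m_P^2$. So they generate a prime ideal of height $n-1$ with regular quotient. This ideal lies in the kernel of $P_0\to R$, which also has height $n-1$, again by computing in $E[Y]$. The two primes coincide, so $R$ is regular. ∎

## 5. The multiplicity bound and Theorem C

**Lemma 5.1.** *Let $Y\subset C\subset\mathbb P^{N-1}$ be integral closed subvarieties over an algebraically closed field, with $\dim C=d\ge1$. Suppose that $Y$ lies in no hyperplane, and let $\mu$ be the multiplicity of $C$ along $Y$. Then*
$$\mu N\le2^d\deg C\qquad\text{and}\qquad\mu\,(N-d-\mu)\le\deg C .$$

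*Proof.* Let $Y^\circ\subset Y$ be a dense open set at whose points $C$ has multiplicity $\mu$. We use Bézout's theorem in the following form.

> (B) If distinct points $y_1,\dots,y_j\in Y^\circ$ are isolated points of the base locus on $C$ of a linear system of forms of degree $a$, then $j\mu\le a^d\deg C$.

Indeed, $d$ general members of the system cut out each $y_i$ as an isolated point of $C$, with intersection number at least $\mu$. The intersection numbers at isolated points sum to at most $a^d\deg C$, even if there are excess components [Fu, §§12.2–12.3].

For the first inequality, choose $N$ linearly independent points of $Y^\circ$ as the coordinate points. They form the base locus of the quadrics $S_iS_l$ with $i\ne l$. Apply (B).

For the second, put $j=N-d-\mu$. We may assume $j\ge1$. Let $G\subset(Y^\circ)^j$ be the irreducible variety of linearly independent tuples. Let $G_i\subset G$ be the set of tuples for which $y_i$ is isolated in $C\cap\langle y_1,\dots,y_j\rangle$. It is open, by semicontinuity of fiber dimension. We claim that $G_1\neq\emptyset$.

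Fix $y_1\in Y^\circ$. The projectivized tangent cone of $C$ at $y_1$ lies in the space $\mathbb P^{N-2}$ of lines through $y_1$. It has pure dimension $d-1$ and degree $\mu$. An integral variety of dimension $d-1$ and degree at most $\mu$ spans a linear space of dimension at most $d+\mu-2$. So the support of the cone lies in finitely many linear spaces of at most that dimension.

The projection of $Y^\circ\setminus\{y_1\}$ from $y_1$ is irreducible and spans $\mathbb P^{N-2}$. Also $(d+\mu-2)+(j-1)<N-2$. So we can successively choose $y_2,\dots,y_j\in Y^\circ$ whose projections are linearly independent modulo each of these linear spaces. Then $\langle y_1,\dots,y_j\rangle$ contains no line of the tangent cone, so it meets $C$ in no curve through $y_1$. This proves the claim.

By symmetry every $G_i$ is nonempty, so some tuple lies in all of them. Apply (B) to the hyperplanes containing its span. ∎

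The next proposition holds in every characteristic.

**Proposition 5.2.** *Let $(F,v)$ be a valued function field of rank one and transcendence degree $d$, with $k$ algebraically closed in $Fv$. Put $r=\dim_{\mathbb Q}(vF\otimes\mathbb Q)$ and $\delta=\delta(F,v)$. Then there is a model $R$ with a system of parameters $u_1,\dots,u_r,x_1,\dots,x_\delta$ such that:*

1. *$Fv$ is algebraic over the residue field of $R$;*
2. *$v(u_1),\dots,v(u_r)$ are linearly independent over $\mathbb Q$;*
3. *$e(u,x;R)\le d!$.*

*Proof.* *Step 1: an embedding.* Choose a finite-dimensional $k$-subspace $H_1\subset F$ that contains:

- $1$ and a set of generators of the field extension $F/k$;
- elements whose values span $vF\otimes\mathbb Q$;
- lifts of a transcendence basis of $Fv/k$.

Let $H=H_1^D$ be the span of the products of $D$ elements of $H_1$, and put $N=\dim_k H$. Then $X=\operatorname{Proj}\bigoplus_j H^j\subset\mathbb P^{N-1}$ has function field $F$. Let $\Delta$ be its degree. The Hilbert polynomial of $\bigoplus_jH_1^j$ gives a constant $c_0>0$ with $\Delta=c_0D^d$ and $N=c_0D^d/d!+O(D^{d-1})$. So $N\to\infty$ and $\Delta/N\to d!$ as $D\to\infty$. Fix $D$ so large that
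$$\Delta<(d!+1)\bigl(N-d-2^d\Delta/N\bigr).\tag{3}$$

Choose a basis $s_1=1,s_2,\dots,s_N$ of $H$ by lifting bases of the quotients $H^{v\ge\gamma}/H^{v>\gamma}$. Put $\gamma_i=v(s_i)$ and $\Lambda=\sum\mathbb Z\gamma_i\cong\mathbb Z^r$.

*Step 2: a degeneration.* Let $I\subset k[S_1,\dots,S_N]$ be the homogeneous ideal of $X$ in this basis. Give $S_i$ weight $\gamma_i$. Let $J$ be the ideal spanned by the lowest-weight parts of the homogeneous elements of $I$. It has the same Hilbert function as $I$. So $X_0=\operatorname{Proj}k[S]/J$ has dimension $d$ and degree $\Delta$.

Set $S_1=1$, and let $M$ be the group of Laurent monomials in $S_2,\dots,S_N$. The weight map $M\to\Lambda$ is onto. Let $M_0$ be its kernel, and choose a splitting $\lambda\mapsto\chi^\lambda$. Let $\varphi:k[M]\to F$ send $S_i$ to $s_i$. The value of the image of a monomial equals its weight.

Multiplying generators of $J$ by Laurent monomials, we obtain generators $j_1,\dots,j_b\in k[M_0]$ of $Jk[M]$ such that
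$$j_\nu+(\text{terms of positive weight})\in\ker\varphi\qquad(1\le\nu\le b).\tag{4}$$
Put $W=\operatorname{Spec}k[M_0]/(j_1,\dots,j_b)$. Then
$$X_0\cap\operatorname{Spec}k[M]=W\times\operatorname{Spec}k[\Lambda].\tag{5}$$
In particular, $\dim W\le d-r$.

*Step 3: the model.* By (T1), choose a positive basis $\lambda_1,\dots,\lambda_r$ of $\Lambda$ in which all the positive weights occurring in (4) have nonnegative coordinates. Put
$$u_i=\varphi(\chi^{\lambda_i}),\qquad A=\varphi(k[M_0])[u_1,\dots,u_r]\subset\mathcal O_F,\qquad R=A_v .$$
The fraction field of $A$ contains every $s_i$, so $R$ is a model. Assertion 2 is clear. The residue field $\kappa$ of $R$ contains the residues of the $s_i$ of value zero, and hence those of all elements of $H\cap\mathcal O_F$. This gives assertion 1.

By (4), $\varphi(j_\nu)\in(u)A$. So $\bar R=R/(u)$ is a quotient of $\mathcal O_{W,z}$ for a point $z\in W$ with residue field $\kappa$. With $s=\operatorname{trdeg}(\kappa/k)$ we have $\dim R=d-s$, and so
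$$\delta=(d-s)-r\ \le\ \dim\bar R\ \le\ \dim\mathcal O_{W,z}\ \le\ (d-r)-s=\delta .$$
Both rings therefore have dimension $\delta$, and $e(\bar R)\le m:=e(\mathcal O_{W,z})$.

Choose $x_1,\dots,x_\delta\in R$ lifting a system of parameters of $\bar R$ of multiplicity $e(\bar R)$. Then $(u,x)$ is a system of parameters of $R$, and
$$e(u,x;R)\le e(x;\bar R)\le m.$$

*Step 4: $m\le d!$.* Let $Y\subset X_0$ be the closure of $\overline{\{z\}}\times\operatorname{Spec}k[\Lambda]$, with its reduced structure. The extension $\kappa/k$ is separable and $k$ is algebraically closed in $\kappa$. So $Y$ is geometrically integral.

On $Y$, the function $S_i/S_1$ equals $\bar y_i\chi^{\gamma_i}\in\kappa[\Lambda]$, where $\bar y_i$ is the residue of $s_i/\varphi(\chi^{\gamma_i})$. By the choice of the basis $(s_i)$, the elements $\bar y_i$ belonging to any one weight are linearly independent over $k$. Hence the $N$ functions $S_i/S_1$ are linearly independent on $Y$. So $Y_{\bar k}$ lies in no hyperplane.

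By (5), the local ring of $(X_0)_{\bar k}$ at the generic point of $Y_{\bar k}$ is flat over $\mathcal O_{W,z}$, with closed fiber a field. So it also has dimension $\delta$ and multiplicity $m$. Note that $\dim Y=s+r=d-\delta$.

Let $C$ run over the $d$-dimensional components of $(X_0)_{\bar k}$ that contain $Y_{\bar k}$. Let $\ell_C$ be the length of $(X_0)_{\bar k}$ at the generic point of $C$, and $\mu_C$ the multiplicity of the reduced variety $C$ along $Y_{\bar k}$. Then
$$m=\sum_C\ell_C\mu_C,\qquad\sum_C\ell_C\deg C\le\Delta .$$
The first inequality of Lemma 5.1 gives $\mu_C\le2^d\Delta/N$. The second then gives
$$m\bigl(N-d-2^d\Delta/N\bigr)\le\sum_C\ell_C\,\mu_C\,(N-d-\mu_C)\le\Delta .$$
By (3), $m<d!+1$. ∎

**Proof of Theorem C.** We may take $d=\operatorname{trdeg}(F/k)$. The algebraic closure $k'$ of $k$ in $Fv$ is separable over $k$, so it lifts into $F^h$. Apply Proposition 5.2 to $Fk'$ over $k'$, obtaining $R$ and $u_1,\dots,u_r,x_1,\dots,x_\delta$, with $\delta\ge1$. Let $\xi\subset R$ lift a separating transcendence basis of the residue field of $R$ over $k'$.

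A system of parameters is algebraically independent over any subfield. So
$$Q=k'(\xi)[u,x_1,\dots,x_\delta]_{(u,x_1,\dots,x_\delta)}$$
is a regular local subring of $R$ of the same dimension. The map $Q\to R$ is essentially of finite type and quasi-finite, with separable residue extension. Hence the map of strict henselizations $Q^{sh}\to R^{sh}$ is finite, with trivial residue extension. It follows that
$$\operatorname{rank}_{Q^{sh}}R^{sh}=e(u,x_1,\dots,x_\delta;R)\le d!.\tag{6}$$

Put
$$E_0=k(\xi,u,x_1,\dots,x_{\delta-1}),\qquad L=E_0(x_\delta)\subset F^h,\qquad\Omega=L^hE_0^{\rm sep}\subset\bar F .$$
The group $vF/vE_0$ is torsion and $Fv/E_0v$ is algebraic. By (T2), $E_0^{\rm sep}$ has the same value group and residue field as $\bar F$. So $\mathcal O_\Omega$ is strictly henselian and $\bar F/\Omega$ is immediate. Also $k'\subset\Omega$, so $\mathcal O_\Omega$ dominates $Q$.

Extend $R\subset\mathcal O_{\bar F}$ to a local homomorphism $R^{sh}\to\mathcal O_{\bar F}$. By the universal property, it sends $Q^{sh}$ into $\mathcal O_\Omega$. It is injective on $Q^{sh}$, because $Q^{sh}$ is a domain algebraic over $Q$. Thus (6) gives
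$$[F\Omega:\Omega]\le d!<p.$$
By (T2) this degree is a power of $p$. Hence $F\subset\Omega$.

So $F^h=FL^h$ is a finite subextension of the Galois extension $L^hE_0^{\rm sep}/L^h$. By Galois theory, $F^h=L^hE$ for some finite separable extension $E/E_0$. That is, $F^h=E(x_\delta)^h$, and $(F,v)$ is ruled. ∎

## 6. Proof of Theorem B

**Rank one.** We prove (U) by induction on the pair $(\operatorname{trdeg}(F/k),\delta(F,v))$, ordered lexicographically. If $\delta=0$, apply Lemma 3.3. Otherwise $(F,v)$ is ruled, and by Proposition 3.2 we may assume that $F=E(x)$ as in Section 4. If $vE$ is dense, apply Proposition 4.1 and the induction on $\delta$. If $vE$ is discrete, apply Proposition 4.2 and the induction on the transcendence degree.

**Arbitrary rank.** The reduction to rank one is due to Zariski and, in general, to Novacoski and Spivakovsky [NS]. We give the short argument needed here.

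The rank is finite, and we induct on it. Rank zero is trivial. If the rank exceeds one, decompose $v$ into a coarsening $v_1$ and a valuation $\bar v$ on $Fv_1$, both of smaller rank.

The extension $Fv_1/k$ is separable. Otherwise there would be a nontrivial relation $\sum c_ia_i^p=0$ with $a_i\in Fv_1$ and with $c_i\in k$ linearly independent over $k^p$. Scaling the $a_i$ so that their least $\bar v$-value is zero and reducing would give such a relation in $Fv$, which is impossible.

Let $Z\subset\mathcal O_F$ be finite. By induction there is a regular model $R_1\supset Z$ for $v_1$. Let $y_1,\dots,y_n$ be regular parameters of $R_1$. An element of $R_1\setminus\mathcal O_F$ is a unit of $R_1$ whose inverse lies in $\mathcal O_F$. So $R_1=A_{\mathfrak p}$ for a finitely generated algebra $A\subset\mathcal O_F$ containing $Z$ and the $y_i$, where $\mathfrak p$ is the center of $v_1$.

Apply the induction hypothesis to $\bar v$ on the residue field of $R_1$, obtaining a regular model that contains $A/\mathfrak p$. Lifts to $R_1$ of its elements lie in $\mathcal O_F$. After adjoining finitely many such lifts to $A$, we may assume that $\bar R=(A/\mathfrak p)_{\bar v}$ is regular.

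Choose $a\in A\setminus\mathfrak p$ with $a\mathfrak p\subset(y_1,\dots,y_n)A$, and put
$$A'=A[y_1/a,\dots,y_n/a]\subset R_1\cap\mathcal O_F,\qquad\mathfrak p'=(y_1/a,\dots,y_n/a)A'.$$
The ring $A'/\mathfrak p'$ is a quotient of $A/\mathfrak p$, and it maps compatibly to the residue field of $R_1$. So it equals $A/\mathfrak p$. Thus $\mathfrak p'$ is the center of $v_1$ on $A'$, and has height $n$.

The local ring $A'_v$ therefore has dimension at least $n+\dim\bar R$, and its maximal ideal is generated by $n+\dim\bar R$ elements. It is a regular model containing $Z$. ∎

Theorems B and C together prove Theorem A.

## 7. Applications

A field $K$ is *large* if every smooth integral $K$-variety with a $K$-point has a Zariski-dense set of $K$-points. Hypothesis (R4) of [ADF] says that a large field is existentially closed in every extension that has a rational place. It is known for perfect fields [Ku1], and in transcendence degree at most three by [CP]. For function fields in general it is known after a finite purely inseparable extension of constants [KK3].

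**Corollary 7.1.** *Let $K$ be a large field of characteristic $p>d!$. Let $F/K$ have transcendence degree at most $d$ and carry a valuation, trivial on $K$, with residue field $K$. Then $K$ is existentially closed in $F$.*

*Proof.* We may assume that $F/K$ is finitely generated. Large fields are infinite, so Theorem A gives a smooth variety with function field $F$ on which the valuation has a center. The center is a $K$-point. Hence the $K$-points are dense, which is equivalent to $K$ being existentially closed in $F$. ∎

The existential theory of $\mathbb F_q((t))$ with parameter $t$ is known to be decidable assuming resolution of singularities [DS] or (R4) [ADF]. Unconditionally, Anscombe and Fehm [AF] decide sentences in the language of rings with four existential quantifiers.

**Corollary 7.2.** *Let $q$ be a power of a prime $p>d!$. There is an algorithm that decides whether a given locally closed set $X\subset\mathbb A^n$ over $\mathbb F_q(t)$, of dimension at most $d$, has an $\mathbb F_q((t))$-point. In particular, truth in $\mathbb F_q((t))$ is decidable for existential ring sentences with $d+1$ quantifiers and parameters from $\mathbb F_q(t)$.*

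*Proof.* We follow the strategy of [ADF]. Put $K=\mathbb F_q((t))$. Let $\mathcal T$ be the recursively axiomatized theory of henselian valued fields that contain $\mathbb F_q(t)$, have residue field $\mathbb F_q$, and in which $t$ has least positive value.

If $X(K)\ne\emptyset$, then $X$ has a point in $\mathbb F_q(t)^h$ by Greenberg's approximation theorem [Gr]. So it has a point in every model of $\mathcal T$.

Conversely, suppose that $X$ has a point in a model $M$ of $\mathcal T$. We may assume that $M$ is $\aleph_1$-saturated. Let $w$ be the coarsening of its valuation by the convex subgroup $\mathbb Z\,v(t)$. Then $w$ is henselian and trivial on $\mathbb F_q(t)$, and by saturation its residue field is $K$.

By [ADF, Proposition 4.5], a partial section of the residue map of a henselian valued field extends to a full section in an elementary extension, provided the residue field is separable over the domain of the partial section. Since $K/\mathbb F_q(t)$ is separable, some elementary extension of $(M,w)$ therefore has a coefficient field $K^*\supset\mathbb F_q(t)$, and $K^*$ is isomorphic over $\mathbb F_q(t)$ to an elementary extension of $K$. In particular, $K^*$ is large.

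The given point generates an extension of $K^*$ of transcendence degree at most $d$ with a rational place. By Corollary 7.1, $X(K^*)\neq\emptyset$, and hence $X(K)\ne\emptyset$.

Thus $\mathcal T$ proves or refutes the sentence "$X$ has a point", and enumerating proofs decides which. For the last assertion, a system of equations and inequations in $d+1$ variables either defines a set of dimension at most $d$ or has no nonzero equation. The latter case is trivial because $K$ is infinite. ∎
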